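# Planar graphs are intersection graphs of segments with boundedly many directions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Scheinerman conjectured that every planar graph is an intersection graph of segments, and West conjectured that four directions suffice. The first conjecture is true and the second is false. We prove that a constant number of directions suffices: any 250 prescribed directions will do, with parallel segments disjoint.

## 1. Introduction

Chalopin and Gonçalves [4] proved Scheinerman's conjecture [13]. Gonçalves, Isenmann and Pennarun [9] gave a simpler proof through L-shapes. Neither proof bounds the number of directions by a constant. Biedl's version [2] of the second proof uses $O(n)$ directions for $n$ vertices.

A graph is in PURE-$k$-DIR if it is the intersection graph of segments with at most $k$ directions, parallel segments being disjoint. Bipartite planar graphs are in PURE-2-DIR [6, 10]. Three directions suffice for triangle-free planar graphs [3], and more generally for 3-colourable ones [7]. West [14] conjectured that all planar graphs are in PURE-4-DIR, and Gonçalves [8] disproved this. To my knowledge, no bound independent of $n$ was known, even if parallel segments may intersect.

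**Theorem 1.** *Fix any 250 directions. Every planar graph is the intersection graph of segments with these directions, in which parallel segments are disjoint.*

So the least $k$ for which all planar graphs are in PURE-$k$-DIR exists, and $5\le k\le 250$. The upper bound has not been optimised.

Section 2 gives a combinatorial condition under which prescribed directions can be realised. Its linear system and tiling argument follow the three-direction proof of Gonçalves [7], who credits the approach to Felsner. A related condition, without control of directions, appears in [5]. Sections 3–7 construct an assignment satisfying the condition. They apply the Four Colour Theorem [1] between separating 4-cycles, and show that the mismatches between these colourings do not accumulate.

**Conventions.** Every planar graph is an induced subgraph of a plane triangulation, so we treat only triangulations. Unless stated otherwise, faces are bounded, and faces and cycles are traversed counterclockwise. The *disc* of a cycle is the subgraph on or inside it. We write $u\sim v$ for adjacency.

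## 2. Realising prescribed directions

Let $D$ be a triangulation, and let $\theta:V(D)\to\mathbb R/\pi\mathbb Z$ differ on adjacent vertices. For a directed edge, let $\alpha(uv)\in(0,\pi)$ be congruent to $\theta(v)-\theta(u)$. For a cycle put $W(C)=\frac1\pi\sum_{uv\in C}\alpha(uv)$. This is an integer between $1$ and $|C|-1$.

A triangle is *negative* if $W=1$ and *positive* if $W=2$. Obtain $D^\circ$ by deleting all vertices inside negative triangles. A *cluster* is a maximal set of negative faces of $D^\circ$ connected through shared edges. A *strip* consists of triangles $v_iv_{i+1}v_{i+2}$, $1\le i\le m$, on distinct vertices, **with $m\le4$**.

Call $\theta$ *good* for $D$ if the outer triangle is positive and:

- **(G1)** No cycle of $D^\circ$ with $W=1$ has a vertex of $D^\circ$ inside.
- **(G2)** Every cluster is a strip, and a cluster containing an outer edge is a single face.
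- **(G3)** For each negative face of $D^\circ$, $\theta$ is good for the mirror image of its disc in $D$.

A cycle with $W=1$ goes once round the circle of directions. So does any cycle formed by some of its vertices in the same order. By (G1), all faces inside it are therefore negative. The boundary of a cluster has $W=1$. It has no exterior chord, since such a chord would give a cycle violating (G1).

We also need the following fact.

**(S)** *If a set $Y$ of at least three vertices spans at least $|Y|-2$ negative faces of $D^\circ$, then $Y$ lies in one cluster.*

To see this, take a block of the graph formed by those faces. Suppose it has $y$ vertices, $e$ edges, $t$ of those faces, other faces $C_i$, and outer cycle $C$. Then
$$t+\sum W(C_i)=W(C)+e-|C|.$$
The bound $W(C_i)\le|C_i|-1$ and Euler's formula give $t\le y-1-W(C)$. Summing over blocks, we find that there is only one block, that it spans $Y$, and that $W(C)=1$. This proves (S).

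**Theorem 2.** *Let $\theta$ be good for $D$, and let $\varepsilon>0$. Let three lines with the directions of the outer vertices bound a triangle $\Delta$. At each corner of $\Delta$, forbid finitely many rays from that corner, all in one open quadrant of the two lines other than the quadrant of $\Delta$. Then the inner vertices have segments of directions $\theta$ which, together with the three lines, have intersection graph $D$. The segments lie within $\varepsilon$ of $\Delta$ and avoid the corners and the forbidden rays. All intersections are proper crossings.*

*Proof.* We use induction on $|V(D)|$.

**Step 1: local models.** Let $pqr$ be a negative face. Suppose $p$ and $q$ are already drawn and cross at a point $o$ lying on no other object. Suppose also that a ray from $o$ of direction $\theta(r)$ is *free*, meaning that it meets nothing except at $o$.

To *insert* $r$, translate this ray slightly so that, coming from infinity, it crosses $p$, then $q$, and stops just afterwards. Fill the resulting small triangle using (G3) and induction. Finitely many free rays with directions between $p$ and $r$ can be moved from $o$ to $r\cap p$. They then lie in the quadrant opposite the small triangle, and we keep them free by forbidding them. In the same way we can keep rays free in the opposite quadrant at $o$.

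Given a cluster $P$ and a vertex $a$ of it, we build a *model* of $P$ and the insides of its faces. In the model, $a$ is a line, and the other vertices of $P$ are rays going to infinity on a chosen side of it. The order of their directions is their order on the boundary of $P$.

A strip has an edge $au$ with at most one triangle on one side. Start with $a$ and $u$ crossing. Insert the third vertex of that triangle, if there is one, with $p=a$. The quadrant needed for the other side of $au$ is opposite the small triangle, so its rays stay free. Then insert the vertices on that side in order, each time choosing $p$ so that the next triangle contains $pr$.

A single insertion also gives a *corner model* of a one-face cluster at a corner of $\Delta$. We place its small triangle in an adjacent quadrant with no forbidden ray, and forbid the given rays when filling it.

**Step 2: coordinates.** Give each vertex $v$ of $D^\circ$ a line $\ell_v$ of direction $\theta(v)$, described by one real offset. For each edge put $x_{uv}=\ell_u\cap\ell_v$. Let $S_v$ be the convex hull of the points $x_{uv}$ with $u\sim v$.

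A face $f=uvw$ gives a triangle $x_{uv}x_{vw}x_{wu}$. It is a point exactly when a linear function $\sigma_f$ of the offsets vanishes. Otherwise it is counterclockwise if $f$ is positive and clockwise if $f$ is negative. The directed sides telescope on each line, so
$$\text{the boundaries of these triangles sum to }\partial\Delta. \tag{1}$$

Summing $W$ over the faces shows that there are as many negative faces as inner vertices. Suppose the outer lines pass through the origin and $\sigma_f=0$ for all negative $f$. By (1) the positive triangles have total area zero, so all lines pass through the origin. Hence the outer offsets and the $\sigma_f$ of the negative faces form a coordinate system.

**Step 3: the invariant.** Start with $\sigma_f=0$ for all negative faces. We *resolve* the clusters one at a time, keeping $\sigma_f=0$ on the unresolved ones. The resolved clusters $P$ have small, pairwise disjoint closed round discs $B_P$ with these properties:

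- $B_P$ meets only the segments $S_v$ with $v\in P$.
- The points $x_{uv}$ in $B_P$ are exactly those of the edges of $P$, and they lie in its interior.
- $B_P$ contains a truncated model of $P$ on the lines $\ell_v$. The piece of $v$ reaches $\partial B_P$ exactly where $S_v$ does, or where $\ell_v$ does if $v$ is outer.
- At most one $S_v$ leaves $B_P$ in both directions.

These properties survive small perturbations.

The *tiles* are the nondegenerate positive triangles and the exterior of $\Delta$, which we assign to the outer face. By (1), they tile the plane outside the discs. There, every point of $S_v$, with finitely many exceptions, is flanked on both sides by tiles of faces containing $v$. This holds because the closed walk through the points $x_{uv}$ passes it in both directions. So outside the discs no two segments overlap, and no segment of positive length enters a tile.

**Step 4: an isolated cluster.** Let $n=|V(D^\circ)|$, and let $t>0$ be the number of unresolved negative faces. The offsets with $\sigma_f=0$ on these faces form a space $E$ of dimension $n-t$. Perturb to a generic point of $E$. Translation and scaling restore the outer lines.

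Let $\Pi$ be the finite set of points outside the discs that lie on at least three segments, and put $m=|\Pi|$. For $z\in\Pi$ let $V_z=\{v:z\in S_v\}$. These segments are not all parallel, because they do not overlap and their endpoints are crossing points. By genericity, the lines of $V_z$ are concurrent throughout $E$.

Join consecutive points of $\Pi$ along each segment. If $n_1$ segments meet $\Pi$, this gives a graph with $e=\sum|V_z|-n_1$ edges.

This graph is plane. Two edges cannot cross in a disc, by the invariant. If they crossed elsewhere, exactly two segments would contain the crossing, so at most two tiles would have a vertex there. Another tile would then cover a half-disc at the crossing, and one of the two segments would enter it.

The placements of $\Pi$ that preserve the edge directions, allowing length zero, form a space of dimension at most $3m-1-e$. For collinear $\Pi$ the graph is a forest, and the dimension is $2m-e$. Otherwise extend the graph to a triangulation of $\Pi$. This has at most $3m-6$ edges and allows only translations and scalings, and deleting an edge adds at most one dimension.

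A point of $E$ is determined by such a placement and the other $n-n_1$ offsets. Hence $n-t\le n-n_1+3m-1-e$, that is,
$$t\ge1+\sum_{z\in\Pi}(|V_z|-3).$$
Thus at least $|V_z|-2$ negative faces are collapsed to some point $z$. By (S), $V_z$ is exactly the vertex set of one unresolved cluster $P$.

**Step 5: resolving $P$.** If $z$ is a corner of $\Delta$, then $P$ is a single face, and we use the corner model.

Otherwise the face across each boundary edge $uv$ of $P$ is positive. Its third vertex is not in $P$, so it gives a tile with angle $\alpha(uv)$ at $z$. These angles sum to $\pi$, and no other tile has a vertex at $z$. So one further tile covers a half-disc at $z$, bounded by $\ell_a$ for some $a\in P$. The segment $S_a$ passes through $z$, and the other segments of $P$ leave $z$ only on the side opposite this half-disc. We use the corresponding model.

Scale the model down, and give the coordinates $\sigma_f$, $f\in P$, their values in it. These values determine the lines of $P$ up to translation. At a small enough scale the invariant holds, with a small disc around $z$. Discs not at a corner can be chosen to avoid the forbidden rays.

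**Step 6: conclusion.** When all clusters are resolved, perturb so that no three lines are concurrent and no two coincide. Take the segments $S_v$ together with the models.

All required intersections are present, and the discs contain no others. An intersection of nonadjacent segments outside the discs would not be a vertex of any tile, so their flanking tiles would overlap. Outside the discs, the inner segments lie in $\Delta$. Finally, extend all segments slightly. ∎

## 3. Four-colouring tools

The colours $0,1,2,3$ form two *classes*, $A=\{0,1\}$ and $B=\{2,3\}$. An edge is *pure* if its ends are in the same class. A colouring $\varphi$ gives a directed edge $uv$ the *weight* $\varphi(v)-\varphi(u)\bmod4$, taken in $\{1,2,3\}$. We sometimes allow one monochromatic edge on the boundary of a disc. It has weight 4 counterclockwise and 0 clockwise.

A *quad* is an induced 4-cycle, and its *diagonals* are its two pairs of opposite vertices. A diagonal is *split* if its ends have a common neighbour inside the quad. A coloured quad is *tame* if some diagonal lies within one class. It is *alternating* if its classes read $ABAB$. Tame quads have weight 8.

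A *system* is a plane graph with ordinary edges and *ties* $u\equiv v$, which require equal colours. Two vertices are *tied* if they are equal or joined by a path of ties. The system is *consistent* if no ordinary edge has tied ends. Consistent systems are 4-colourable, by the Four Colour Theorem. The next lemma consists of the standard folding argument (compare [11]) and Kempe's argument.

**Lemma 3.** *Let $pqrs$ be a face of a consistent system, possibly the outer face, bounded by ordinary edges.*

1. *If adding $p\equiv r$ is inconsistent, then every $q$–$s$ path contains a vertex tied to $p$ or $r$, and $q\equiv s$ can be added.*
2. *Some colouring uses exactly three colours on $pqrs$.*

*Proof.* In part 1 there is a $p$–$r$ path of vertices tied to $p$ or $r$. By planarity it meets every $q$–$s$ path. If $q\equiv s$ also failed, an edge of the face would have tied ends.

For part 2, suppose the face has two or four colours. Partition the colours into two pairs, one containing the colours of $p,r$ and the other those of $q,s$. The corresponding Kempe chains, which follow both edges and ties, cannot connect both diagonals. Exchange the colours on a suitable chain. ∎

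Let $C$ be a triangle or quad. A *skeleton* of its disc is obtained by deleting the insides of some triangles and quads other than $C$, so that no triangle other than $C$ has a vertex inside. Declare some directed edges *special*, and call a cycle special if it traverses one.

**Lemma 4.** *Suppose $C$ is a triangle with at least two special edges, a special quad, or a quad with no split diagonal. Delete the insides of all triangles other than $C$. Then the maximal nonspecial quads other than $C$ have disjoint interiors.*

*Proof.* Two overlapping quads that are not nested share a diagonal $\{p,q\}$. Their union is bounded by a nonspecial 4-cycle with a common neighbour of $p,q$ inside. A chord of this cycle would be exterior, and would create a triangle with a vertex inside. That triangle would be $C$ and would have two nonspecial edges, which is impossible. So the union is a quad, and by maximality it is $C$. This contradicts the hypothesis. ∎

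Deleting the insides of these maximal quads gives a skeleton, called the *piece*. Each of its quads other than $C$ is a face or is special. If a face $R$ is later replaced by its own piece, every quad with vertices both inside and outside $R$ is special.

In our coloured skeletons, the vertices of $C$ in each class are consecutive on $C$. Consider the subgraphs induced by $A$ and by $B$, and call their components that meet $C$ *pinned*. The colouring is *safe* if:

- all quad faces are tame;
- every quad other than $C$ is tame or traverses an edge of weight at least 2 with both ends pinned.

**Lemma 5.** *A safely coloured skeleton can be enlarged inside its alternating faces, and safely recoloured, so that no alternating face remains. Old vertices keep their classes, and pinned vertices keep their colours. No new quad face contains an edge of $C$ of weight at least 2, or shares a diagonal with the old face containing it.*

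*Proof.* Let $F=puqv$ be alternating. By planarity, the ends of one diagonal, say $p$ and $q$, lie in different components of their class. One of these components is not pinned. By exchanging its two colours, we can make the colours of $p,q$ equal or different at will.

Suppose first that $F$ has no split diagonal. Take its piece, with the edges of $C$ of weight at least 2 special. Outside it, add a tie or an edge $uv$, according to the present colours of $u,v$. Add a tie in each quad face by Lemma 3, and colour the system. After renaming colours and adjusting $p,q$, the two colourings agree on $F$.

Otherwise add a vertex $z$ that splits a diagonal, with its edges to $F$. If $z$ has four neighbours on $F$, give $p,q$ the same colour and give $z$ a free colour. If not, colour $z$ properly in the class of the other diagonal. The new quad faces are then alternating.

A quad with vertices both inside and outside $F$ contains a diagonal of $F$, so it is tame. Thus safety is preserved, and we repeat. The last assertion of the lemma follows by induction, since the new quad faces that survive all arise from the first operation. ∎

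**Lemma 6.** *Let $R=sxyw$ be a quad, and take its piece with $sx$ special. Call a colouring of this piece allowed if every quad face has a monochromatic diagonal, and in every face $wuxu'$ either $u,u'$ have the same colour or $u\sim s$. Then one of the following families of colourings of $R$ extends entirely to allowed colourings:*

1. *those with exactly three colours;*
2. *those in which $x,w$ agree;*
3. *those in which $s,y$ agree, together with those with four colours.*

*Proof.* By maximality there is at most one face $wuxu'$, and $u\ne s$. Add $u\equiv u'$ unless $u\sim s$. We can then consistently add, outside $R$, any one of $s\equiv y$, $x\equiv w$, or an edge $sy$. After that we can add ties in all other quad faces.

By Lemma 3(2), at least one of the two three-colour patterns extends. If both do, option 1 holds. If only the pattern with $x,w$ equal does, the tie $s\equiv y$ yields the two-colour pattern, so option 2 holds. If only the other does, the tie $x\equiv w$ yields the two-colour pattern and the edge $sy$ yields the four-colour pattern, so option 3 holds. ∎

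## 4. The recursive construction

We shall give the directed edges integer weights with $\omega(uv)+\omega(vu)=4$, such that every triangle has weight 4 or 8. Eventually $W=\omega/4$ on cycles, so we use the words negative, positive and cluster accordingly.

### Jobs

A *job* is a triangle or quad $C$, together with its disc and *outer weights* on $C$ that sum to 8. It may have a designated *ear edge* and designated *ports*. A cluster outside the job may gain one face across the ear edge, and a port is an edge at which the job can accept such a face. Lemma 8 makes this precise.

The triangular jobs are:

- **T.** The weights are $3,3,2$, or $4,j,4-j$ with $1\le j\le3$. The ear edge is a lightest edge, unless stated otherwise.
- **Z.** The weights are $4,3,1$ in either order. The edge of weight 1 is a port.

The jobs with $C=abcd$ are:

| Type | Outer colours | Weights of $ab,bc,cd,da$ | Ear edge | Ports |
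|---|---|---|---|---|
| X | 0,1,0,1 | 1,3,1,3 | $bc$ | $ab,cd$ |
| N↓ | 0,1,0,2 | 1,3,2,2 | $bc$ | $ab$ |
| N↑ | 0,1,0,2 | 1,3,2,2 | $cd$ | $ab$ |
| Y↓ | 0,1,0,3 | 1,3,3,1 | $bc$ | $ab$ |
| Y↑ | 0,1,0,3 | 1,3,3,1 | $cd$ | $ab$ |

We work up to two symmetries that preserve counterclockwise weights. One adds 2 to all colours. The other, *reflection*, mirrors the plane, replaces $\varphi$ by $1-\varphi$, and reverses paths. Up to these symmetries, every tame nonalternating quad has the colours of X, N or Y. A Y job can also be specified by choosing either edge of weight 1 as its port and either edge of weight 3 as its ear edge.

A quad job or Z job may have one *marked* edge, of weight 1. We label an X job so that its marked edge is $ab$.

For a job with inner vertices, we choose a skeleton $H$ with *inner weights*, again summing to 8 on $C$. Its faces become the *children*, and these weights become their outer weights. A negative face is first mirrored, without changing any directed edge weight, so that its sum becomes 8. Triangular children are T jobs unless stated otherwise.

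Once the children are solved, every edge of the disc has an inner weight. On $C$, the outer and inner weights of $uv$ differ by $\psi(v)-\psi(u)$ for some function $\psi$. Put $\psi=0$ inside, and add this difference to every edge to obtain the outer weights on the whole disc. This does not change the weight of any cycle.

The whole triangulation is a T job with weights $3,3,2$. For each job, use the first case below that applies.

### Case 1: a Y job with $\{b,d\}$ split

Give an inner common neighbour $x$ of $b,d$ colour 0, and keep the outer colours. The *first part* is $abxd$ and the *second part* is $xbcd$. Each part is either a quad or a *diamond*, that is, two triangles sharing the chord $ax$ or $xc$. These faces form $H$.

The edges at $b$ form the *$b$-side*, and those at $d$ form the *$d$-side*. Let $\tau_2$ be the side of the ear edge. Choose a side $\tau_1$ as follows.

- If the second part is a diamond, take $\tau_1\ne\tau_2$.
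- If only the first part is a diamond and $ab$ is unmarked, take the $d$-side.
- Otherwise take the $b$-side.

If part $i$ is a diamond, give its chord the weights 0 and 4 so that its triangle on side $\tau_i$ is negative. The zero direction runs from $c$ towards $a$ if $\tau_i$ is the $b$-side, and from $a$ towards $c$ otherwise. The positive triangle of a first diamond is a Z job.

If part $i$ is a quad, it is a Y job with its ear edge on side $\tau_i$. Its port is $ab$ if $i=1$, and lies on side $\tau_1$ if $i=2$. If only the first part is a diamond, mark the edge of weight 1 of the second part that is not its port.

### Case 2: X with a split diagonal, or N↓ or Y↓ with $\{a,c\}$ split

For X, reflect if necessary, keeping the ear edge, so that $\{a,c\}$ is split. The mark may then be on $cd$. An inner common neighbour $u$ gives a first part $abcu$ and a second part $aucd$, each a quad or a diamond. Keep the outer colours, and colour $u$ as follows.

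- For N↓ and Y↓, use the colour in $B$ different from that of $d$, and then apply Lemma 5.
- For X, use colour 1 if both parts are quads, and colour 2 if the second part is a diamond.
- In the remaining, *exceptional*, case for X, use colour 3. The second part is a Y↑ job with port $cd$ and ear edge $au$. The triangle $bcu$ has ear edge $bc$.

### Case 3: all other jobs

Take the piece and add the constraint shown below. A tie between adjacent vertices replaces their edge, and the other constraints are drawn outside $C$. After renaming, every colouring of the system has the listed boundary colours.

| Job | Special edges | Constraint | Inner colours | Raised edge |
|---|---|---|---|---|
| T, with $C=abc$ and ear edge $bc$ | all of $C$ | none | 2,1,3 | |
| Z | weights 3 and 4 | tie the ends of weight 4 | 0 and 1, giving the outer weights | |
| X | $bc,da$ | $b\equiv d$ | 0,1,3,1 or the outer colours | $cd$ |
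| N↓ | $bc,cd,da$ | edge $bd$ | 0,1,3,2 or the outer colours | $cd$ |
| Y↓ | $bc,cd$ | $c\equiv d$ | 0,1,3,3 | $cd$ |
| N↑ | $bc,da$ | $b\equiv c$ | 0,1,1,2 | $bc$ |
| Y↑ | $bc,cd$ | $b\equiv c$ | 0,1,1,3 | $bc$ |

In a quad job, the *raised* edge gains one unit of weight and the ear edge loses one. No edge is raised if the outer colours occur.

**(a) Shielding the ear.** Omit this step for Z and N↑. Let $t$ be the triangular face on the ear edge, let $x$ be its apex, and let $s$ be the tail of the ear edge. Thus $s=c$ for Y↑, and $s=b$ otherwise. For N↓ with $x\sim d$, we also make $bx$ special when forming the piece. In that case $x$ will be pinned, and $bx$ will have weight at least 2.

If the face beyond $sx$ is a quad $R=sxyw$, apply Lemma 6. For options 1, 2 and 3 respectively, add no tie, the tie $x\equiv w$, or the tie $s\equiv y$.

Neither $y$ nor $w$ is an end of the constraint in the table, because $R$ is induced and nonspecial and $x$ is not a common neighbour of $b,d$. So inconsistency arises only in option 3, for X with $y\sim d$ or for Y↑ with $y\sim b$. Step (d) treats these two situations.

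**(b) Further ties.** For X, if the face on $cd$ is a quad $cdy'w'$, add $c\equiv y'$. This is consistent, because $y'$ is an inner neighbour of $d$, hence is not adjacent to $b$, and lies in no earlier tie.

For N↓ and Y↓, consider the faces other than $R$ of the forms
$$auvu'\ \text{ with }v\sim c,\qquad cu'vu\ \text{ with }v\sim a.$$
Add $u\equiv u'$ in each of them, with two omissions. Omit faces containing $d$. If $x\equiv a$, also omit faces of the second form containing $x$.

These ties are consistent by Lemma 3(1), applied to the path $adcv$ or $cdav$. Indeed, $c$ and $d$ are tied to no third vertex, $a$ is tied to no other vertex except possibly $x$, and $v$ is adjacent to $u$ and $u'$.

**(c) Colouring.** Add ties in all remaining quad faces other than $R$, and colour the system. In option 1, use exactly three colours on $R$.

If $x$ has colour 0, or equivalently if $t$ is negative, replace $R$ by its piece with an allowed colouring. Here $sx$ has weight 3 and pinned ends. The resulting colouring is safe. Apply Lemma 5 to obtain $H$.

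**(d) The two inconsistent situations.** For Y↑ with $y\sim b$, use $x\equiv w$ instead of $s\equiv y$. If $x$ gets colour 0, drop this tie. Then, strictly inside the cycle $bcxy$, exchange the two colours different from those of $c$ and $y$. Now $R$ has four colours, so it can still be replaced as in (c).

For X with $y\sim d$, start again as follows. We call this variant X′. Take $bc,da,yd$ as the special edges. Then $R$ is still a face, and $F=dyxc$ is a face or a diamond with chord $cy$.

Add $a\equiv d$, $b\equiv y$, and ties in the other quad faces except $F$. Colour the system with $\varphi(a)=0$ and $\varphi(b)=1$. Set $\varphi(c)=3$ and $\varphi(x)=0$, which is proper because these two vertices lie only on $t$, $R$ and $F$. Replace $R$ and apply Lemma 5 as in (c).

The inner colours of $a,b,c,d$ are $0,1,3,0$, and the raised edge is $da$. If $F$ is a quad, make it the Y↑ job with port $cd$ and ear edge $yx$.

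### The remaining choices for the children

In Case 3, suppose the raised edge has outer weight $j\ge2$. Let $t'$ be the triangular face on it. At most one other edge of $t'$ has weight $j$ in the face beyond it, and we call that edge *sensitive*. In N↓, the ear edge of $t'$ is the raised edge.

Quad children not specified above take their type from their colours. An N or Y child is ↑ exactly when its own edge $cd$ is sensitive. An X child containing the sensitive edge uses it as its ear edge. The ear edge of any other X child is chosen as follows, where $a,b,c,d$ denote vertices of the parent.

- In Case 2, it contains $c$ if possible.
- In Case 3 for X, X′, N↓ and Y↓, it contains $a$ or $c$ if the child does. Otherwise it avoids $b$ and $d$.
- In Case 3 for N↑ and Y↑, it avoids $a$ and $c$.
- For T and Z, it is arbitrary.

These choices are possible, since in Case 3 an X child contains no diagonal of its parent.

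Suppose an X job raises $cd$. By (b) and Lemma 5, the face on $cd$ is either a triangle or a quad $cdy'w'$ coloured $3,1,3,2$. Such a quad is an N↓ child, and this edge is its own $da$, so the edge lies on a triangle of the child's skeleton.

Call this edge *guarded*, both in the X job and in that N child. The ear edge of a T job is also guarded. When a guarded edge lies on a positive triangular face, mark the other two edges of that face in the direction of weight 1.

A child inherits the marks on its boundary, including the mark of its parent. T jobs ignore inherited marks. No job receives two marks. Indeed, a quad cannot contain two edges of a triangle. Guarded and marked boundary edges coexist only in X, where a quad child containing $ab$ contains neither $c$ nor $d$.

### Two consequences

**(E)** *If the face $t$ in (a) is negative, neither of its other edges is an ear edge of the child beyond it.*

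Beyond $sx$ lies a triangle in which this edge has weight 3. The other edge is neither pure nor sensitive, and in X′ it is not the ear edge of $F$.

**(L)** *Consider N↓ or Y↓ in Case 3, with $\varphi(c)=3$. There is no face $auvu'$ with $v\sim c$, $u,v\in A$ and $u'\in B$, unless $u'=d$. There is no face $cu'vu$ with $v\sim a$, $u,v\in B$ and $u'\in A$.*

For faces of the piece, this follows from (b), since an omitted face of the second form has $u=x\in A$. The face $R$ has been replaced if $x\in A$. An offending face inside $R$ would force $w=a$ and $v=x$. By Lemma 6, $u$ would then have the colour of $u'$, or be adjacent to both $a$ and $b$ and so lie in $B$. An offending face created by Lemma 5 would share a diagonal with an old alternating face, because no face contains both $a$ and $c$.

## 5. Cycles of weight 4

The lemmas in this section and the next are proved by induction on the size of the job. Triangles with no inner vertex are trivial.

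For distinct $u,v\in C$, let $\delta(u,v)$ be the outer weight of the edge $uv$. If $u,v$ are opposite, let it be the common outer weight of the two boundary paths from $u$ to $v$. Define $\delta'$ in the same way from the inner weights. Both are at most 6. In $H$, the weights are nonnegative, and no two edges of weight 0 are consecutive on a walk.

**Lemma 7.** *The weight of every nontrivial closed walk in a job is a positive multiple of 4. Every $u$–$v$ path has outer weight $\delta(u,v)+4j$ with $j\ge0$.*

*Proof.* The congruences hold because all faces have weight divisible by 4. By induction, a path through a child can be replaced by a boundary path of that child without increasing its weight. So it suffices to work in $H$, where the first assertion is clear.

Since $\delta$ satisfies the triangle inequality, we need only consider paths of length at least 2 with no other vertex on $C$. In Case 1 these pass through $x$, and the claim is immediate. In Cases 2 and 3 they have inner weight at least 2, which suffices when $\delta'\le5$. The value $\delta'=6$ occurs only from $b$ to $d$ in a Y job. There a path of weight 2 would split $\{b,d\}$, putting us in Case 1. ∎

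A *half* on an edge $uv$ of weight 2 is empty, or is a triangle $uvz$, possibly with one more triangle. This second triangle is glued to $vz$ if $u,v$ have even colours, and to $zu$ if they have odd colours. A properly coloured negative face, with a triangle glued to its pure edge, is a half. Two halves on opposite sides of an edge form a strip.

**Lemma 8.** *In every job, all clusters are strips and none contains two edges of $C$. Moreover:*

1. *The cluster at an edge of outer weight at least 3, or at any edge of a T job, has at most one face. It is empty unless that edge is the ear edge.*
2. *In an N job, the cluster at an edge of weight 2 is a half, except at the ear edge of N↑.*
3. *The cluster at an unmarked port remains a strip when a triangle is glued to the port.*

*Proof.* Negative faces glued in a tree pattern have a boundary walk of weight 4. By Lemma 7 this walk is a simple cycle, and it cannot contain two edges of $C$, as its weight would then be at least 8. So we need only check how the negative faces of $H$ and the clusters of the positive children are glued together. Call the single face in part 1 an *ear*.

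In Case 1, part $i$ reaches its edges of weight 3 with at most one negative face, on side $\tau_i$. For the first part, this face meets the unmarked port of a quad, or at most one ear inside the positive triangle of a second diamond. The negative triangle of a second diamond meets nothing, since $\tau_1\neq\tau_2$. An unmarked $ab$ is a port of a child, unless both parts are diamonds and $\tau_1$ is the $b$-side. In that event its cluster has at most two faces. This proves all the claims.

In Cases 2 and 3, consider an inner edge of $H$.

- *A pure edge.* The side of weight 3 offers at most an ear. The ear meets an unmarked port, another ear, or the pure edge of a negative face, with which it forms a half. In X′ the pure edge $dy$ of $F$ is not a port, but it receives no ear because $yd$ is special.
- *Any other edge of odd weight.* An ear occurs only at the sensitive edge, where it meets at most an ear of $t'$, or in exceptional Case 2. There it forms a cluster of two faces with $abu$.
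- *An edge of weight 2.* Both sides offer halves, except at the ear edge of an N↑ child. Opposite that edge lies $t'$, which offers nothing there.

So all clusters are strips.

At an ear edge of inner weight 2, part 1 follows from (E) if $t$ is negative, and from induction if $t$ is positive. At the other edges it follows directly from induction. Part 2 holds at unchanged edges by the description above. At the raised edge of N↓ there is at most the ear of $t'$.

A port that remains pure is a port of a child or the unused pure edge of a negative face, so part 3 holds there. The only other ports are $cd$ in X and X′. In X its cluster is a half. In X′ it is the port of $F$, or its cluster has at most two faces. ∎

**Lemma 9.** *After the insides of the negative triangles of a job are deleted, no cycle of weight 4 has a vertex inside.*

*Proof.* First consider cycles of $H$. In Case 1, only $C$ encloses a vertex. In Cases 2 and 3, a counterexample would be a 4-cycle with all weights 1 and no inner chord. By safety it is not a quad. An exterior chord would form a triangle enclosing a vertex. This triangle would be $C$, but $C$ does not have two edges of weight 1.

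Now take a counterexample $K$ with maximal interior. By induction it does not lie in one child. Suppose $K$ crosses a quad child between opposite vertices. Replace this subpath by the boundary path that has the child on its left. By Lemma 7 the new closed walk has weight 4, so it is a cycle. It encloses more than $K$, a contradiction.

Hence every subpath through a child joins adjacent vertices of $H$. By the same argument, the edge joining them lies inside $K$. Cutting along these chords gives cycles of weight 4, each lying in a child or in $H$. Those in children have no inner vertex, by induction. One in $H$ encloses no vertex of $H$, so all faces inside it have weight 4 and have been emptied. Thus $K$ has no inner vertex. ∎

## 6. Long cycles have large weight

A *pass* is a path in a job between $u,v\in C$ that has outer weight $\delta(u,v)$ and no other vertex on $C$. It is *forward* or *backward* along an edge of $C$, or it is *diagonal*.

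Cut a pass at its vertices in $H$. By Lemma 7, each resulting *step* is a pass of a child, and the weights of the steps sum to the inner weight $\delta'(u,v)$. If there are several steps, all have positive weight, except possibly a chord in Case 1. If a pass along an edge consists of two steps along edges, it goes round the triangular face on that edge.

**Lemma 10.** *A pass of weight 0 is a single edge. A pass of weight $\delta\ge1$ has length at most $20\delta$.*

*Proof.* We prove the following bounds in order, each by induction.

**Weights 0 and 1.**

(i) *A backward pass along a non-ear edge is a single edge, if that edge has outer weight at least 3 or belongs to a T job.* It is a single step of the same kind. Because negative faces are mirrored, this also covers a step through a negative face that follows one of its edges of weight at most 1.

(ii) *A forward pass along a marked edge has length at most 2.* By the choice of $\tau_1$, it is a single step of the same kind or of kind (i), except in Case 1 with two diamonds. There it may be a chord and a step of kind (i).

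(iii) *A forward pass along a guarded edge, or a backward pass along an ear edge of inner weight 2, has length at most 4.* It is a single step of one of these kinds, or two steps round a triangle. For a guarded edge, the two steps are of kind (i) or (ii). For an ear edge they are of kind (i), by (E).

Every other pass of weight 1 is a single step, or a chord in Case 1 together with a step of kind (i) or (ii). So passes of weight 1 have length at most **4**.

**Weight 2.** A pass of inner weight at most 2 has length at most 8. Indeed, if it is a single step of weight 2, that step is diagonal or runs along a guarded edge, and again has inner weight 2.

The forward pass along the raised edge of N↓ has inner weight 3. As a single step it runs along the ear edge of $t'$. Otherwise any step of weight 2 is diagonal or follows the sensitive edge, and so has inner weight at most 2 in its child. The length is therefore at most 12.

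In a T job, every step of weight 2 is covered by these two bounds. Hence every pass of a T job has length at most 16. The only pass of weight 2 not yet covered is the backward pass along the ear edge of N↑.

We claim that a backward pass along an edge of weight 1 has length at most $20+m$, where $m\le4$ is the size of the cluster at that edge. Such a pass has weight 3.

- Suppose it has several positive steps. None follows the ear edge of an N↑ child, because such edges occur only in N↓, where they avoid $a$ and $b$. So its length is at most $4+16$.
- A single step is covered by induction or by the earlier bounds.
- In Case 1 a chord may be added to such a step. The negative triangle of the first diamond is then added to the cluster, so $m$ also increases.

The same decomposition bounds the remaining pass of N↑, whose ear edge has inner weight 1. Thus passes of weight 2 have length at most **24**.

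**Weight 3.** Backward passes were just treated. Steps of smaller weight that total 3 have combined length at most 28. A diagonal pass, or a forward pass along an ear edge, has inner weight at most 3. If it is a single step of weight 3, that step is of the same kind or lies in a T job. So these passes have length at most 28.

Consider a forward pass along a raised edge. As a single step it lies in $t'$. Otherwise any step of weight 3 is diagonal or follows the sensitive edge. That edge is the ear edge of any quad child containing it. So the length is at most $\max(4+28,\,24+24)$.

In Case 1, a forward pass that uses a chord has just one other step. That step runs along an ear edge or through a T job, so the length is at most 29. The remaining passes have inner weight 3 and are covered by induction. Thus passes of weight 3 have length at most **48**.

**Weight 4.** Steps of weight at most 3 have combined length at most 52 if their weights total 4, and at most 72 if their weights total 5. In particular, passes of Z jobs have length at most 52.

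Call a diagonal pass of weight 4 *quiet* if it starts at the tail of the ear edge or ends at its head. Otherwise call it *loud*.

In Case 3, a diagonal pass of weight 4 is never a single step. Either its diagonal is not split, or the job is ↑ and a face containing the diagonal would be alternating. Its inner weight is at most 4, except for the loud passes from $p$ to $q$ listed here, which may have inner weight 5:
$$(p,q)=(c,a)\text{ in X, X′, N↓, Y↓};\qquad (d,b)\text{ in X′};\qquad (a,c)\text{ in N↑, Y↑}.$$
Call a step of weight 4 in such a pass *critical*. It runs from $p$ to a neighbour of $q$, or from a neighbour of $p$ to $q$.

*Claim. A critical step through an X child or a ↑ child is quiet. In an N↓ or Y↓ job, every critical step is quiet.*

Suppose first that the ear edge of the child is sensitive. Write $t'=ghx'$, where $gh$ is raised. Either $p=g$ and $q\sim h$, or, symmetrically, $q=h$ and $p\sim g$. Assume the former. The child contains exactly one of $g,h$.

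- If its ear edge is $gx'$, it does not contain $q$. So the step starts at the tail $g$.
- If its ear edge is $x'h$, the step runs from some $v\sim g$ to $q$. Then $v\sim h$ as well, so $v=x'$, which is again the tail.

In X′, a critical step through $F$ runs from $d$ to $x$, and $x$ is the head of the ear edge of $F$.

In any other X child, the ear edge runs from an odd colour to an even colour. In X, X′, N↓ and Y↓, our rule makes $a$ its head or $c$ its tail whenever that vertex is present. In X′ it also avoids the odd vertex $b$ and the even vertex $d$. In N↑ and Y↑ it avoids the even vertex $a$ and the odd vertex $c$. In each case the critical step is quiet.

Finally, in N↓ or Y↓, a loud critical step through a ↓ child requires one of the faces described in (L). The only possibility is $u'=d$. But then $vd$ is sensitive and the child is ↑. This proves the claim.

In Case 2, a pass of weight 4 either consists of smaller steps or is a single step through one of the two parts. That step is quiet exactly when the pass is.

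In Case 1 there are three possibilities.

- Both parts are diamonds, and the length is at most 53.
- Only the second part is a diamond. The pass is loud, and consists of a chord and a quiet step.
- Only the first part is a diamond. The pass consists of a chord and a step through the second part, whose port is unmarked. Either both pass and step are quiet and that part is ↑, or both are loud and that part is ↓.

By the choice of $\tau_1$, the third possibility cannot occur for a quiet pass of a ↑ job with unmarked port. Nor can it occur for a loud pass of a ↓ job with unmarked port. When such a ↓ job falls under Case 2, a single step goes through its first part, which is again a ↓ job with unmarked port.

We obtain the following bounds, in this order.

| Pass of weight 4 | Length at most |
|---|---|
| Quiet, in a ↑ job with unmarked port | 53 |
| Quiet, in any job | 54 |
| Loud, in a ↓ job with unmarked port | $\max(72,\,4+54)=72$ |
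| Loud, in Case 1 or in any ↓ job | 73 |
| Loud, in any job | $4+73=\mathbf{77}$ |

**Weights 5 and 6.** The inner and outer weights agree. So the pass is a single step of the same weight, or it consists of smaller steps of positive weight. Since $4,24,48,77$ are at most $20,40,60,80$ respectively, the lemma follows. ∎

**Lemma 11.** *Every cycle $K$, traversed in either direction, satisfies $|K|\le250\,\omega(K)/4$.*

*Proof.* For boundary vertices $u,v$ of a job, let $L(u,v)$ be the greatest length of a $u$–$v$ path of weight $\delta(u,v)$. Such a path is a union of passes, at most one of which has weight 0. Hence $L\le20\delta+1$.

We claim that a $u$–$v$ path of weight $\delta+4j$ has length at most $L+250j$. Cut it at its vertices in $H$ into $m$ paths in children, of weights $\delta_i+4j_i$. By Lemma 7,
$$\sum_{i=1}^m\delta_i=\delta'+4j_0,\qquad j_0\ge0,\qquad j=j_0+\dots+j_m.$$
By induction, it suffices to show that $\sum L_i\le L+250j_0$.

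If $j_0=0$, concatenate paths attaining the $L_i$. The result is a walk of minimum weight, hence a path, so $\sum L_i\le L$.

If $j_0\ge1$, use $m\le2\sum\delta_i+1$, which holds because no two consecutive $\delta_i$ vanish. Then
$$\sum L_i\le22(6+4j_0)+1\le250j_0 .$$

Finally, cut a cycle not contained in one child in the same way. Here $\sum\delta_i=4j_0>0$ and $\sum L_i\le88j_0$, so the claim gives the required bound. ∎

## 7. Proof of Theorem 1

Put $k=250$. We turn the weights into directions by Minty's potential argument [12].

By Lemma 7 there are integers $g(v)$ such that every
$$\mu(uv)=\frac{\omega(uv)+g(u)-g(v)}4$$
is an integer. We have $\mu(uv)+\mu(vu)=1$. By Lemma 11, the costs $k\mu(uv)-1$ have no negative directed cycle. Shortest-path distances therefore give integers $h(v)$ with
$$\rho(uv):=k\mu(uv)+h(u)-h(v)\ge1 .$$
Since $\rho(uv)+\rho(vu)=k$, we also have $\rho(uv)\le k-1$.

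Number the prescribed directions cyclically by $\mathbb Z_k$, and give $v$ the direction numbered $-h(v)$. Along $uv$ the direction advances by $\rho(uv)$ places. So adjacent vertices have different directions, and every cycle satisfies
$$W(K)=\frac1k\sum_{uv\in K}\rho(uv)=\frac{\omega(K)}4 .$$

Lemmas 9 and 8 give (G1) and (G2) for every T job. The mirror image of each maximal negative triangle of a T job is itself a T job, so (G3) follows by induction. The assignment is therefore good for the whole triangulation.

Apply Theorem 2, and shorten the three outer lines to segments. Parallel segments represent nonadjacent vertices, so they are disjoint. ∎

It remains open whether five directions suffice.
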